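\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\newtheorem{eg}[lma]{Example}
\newtheorem*{thm*}{Theorem}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{defintro}[intro]{Definition}
\newtheorem{thmintro}[intro]{Theorem}
\newtheorem{corintro}[intro]{Corollary}
\newtheorem{cnjintro}[intro]{Conjecture}

\newcommand{\acton}{\curvearrowright}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathrm{Prob}}

\title{Shift embeddability of amenable actions of nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

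\begin{abstract}
We prove that a countable group $G$ is nonamenable if and only if a single
cubical shift $([0,1]^d)^G$ contains every amenable action of $G$ on a compact
metrizable space. When $G$ has a nonabelian free subgroup, one can take $d=1$.
No freeness, minimality or dimension hypothesis is needed, and the embeddings
extend affinely to the space of probability measures. They cannot in general
be found by a Baire category argument, since they need not be dense among
equivariant maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An old problem in topological dynamics asks which systems can be reconstructed
by observing finitely many real-valued functions along orbits. For a countable
group $G$ and $d\in\N$, the \emph{cubical shift} is the action of $G$ on
$([0,1]^d)^G$ given by $(g\cdot u)_h=u_{hg}$. If $G$ acts on a compact
metrizable space $X$, then the continuous equivariant maps from $X$ to the
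cubical shift are exactly those of the form
\[I_f(x)=\big(f(h\cdot x)\big)_{h\in G}\]
with $f\colon X\to[0,1]^d$ continuous. The \emph{shift embeddability problem}
is to decide for which $d$, if any, one of these maps is injective. For minimal
homeomorphisms, work of Lindenstrauss \cite{Lin} was brought to its sharp form
by Gutman and Tsukamoto \cite{GT}:

\begin{thm*}[Embedding]
A minimal action of $\Z$ whose mean dimension is less than $d/2$ embeds into
$([0,1]^d)^\Z$.
\end{thm*}

Some bound on the size of the system is unavoidable here, as Lindenstrauss and
Weiss showed in \cite{LW}. For amenable groups, much effort has gone into
finding the right bound. The theorem was extended to $\Z^k$ in \cite{GQT}, and
recently by Gutman and Liu \cite{GL} to actions of amenable groups with the
uniform Rokhlin property and comparison. Dranishnikov and Levin \cite{DL} found
a free isometric action of $\Z$ that embeds into no cubical shift, so mean
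dimension and periodic points are not the only obstructions. Meyerovitch
\cite{Mey} then introduced a finer invariant, the dynamical dimension, and Shi
\cite{Shi} proved a sharp embedding theorem for actions of $\Z$ in terms of it.

For nonamenable groups, obstructions are provided by sofic mean dimension
\cite{Li} and by dynamical dimension. Both invariants need invariant measures
in order to carry information, and so does the almost embedding theorem of
\cite{Mey}. They are therefore silent about \emph{amenable actions} of
nonamenable groups, which never preserve a probability measure. These actions
include the boundary actions of hyperbolic groups and all of their extensions,
and they can be very large. For example, if $Q$ denotes the Hilbert cube, then
$\F_2\acton\partial\F_2\times Q^{\F_2}$ is amenable, while its restriction to
every nontrivial cyclic subgroup has infinite mean dimension. In the Borel
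category, the absence of invariant measures is known to produce finite
generating partitions; see \cite{Tse, Hoc}. We are not aware of an earlier
continuous embedding theorem that applies to systems of this size.

In this paper we solve the shift embeddability problem for the amenable actions
of every group containing $\F_2$: all of them embed into the smallest cubical
shift. For an arbitrary nonamenable group, we show that all amenable actions
embed into one cubical shift that depends only on the group. Both results rest
on the following linear form of paradoxicality, in which matrices over the
group ring act by left convolution.

\begin{defintro}\label{df:doubling}
Let $d\in\N$. A countable group $G$ is \emph{$d$-doubling} if there are
$a,b\in M_d(\R[G])$ and $c>0$ such that
\[\|a\xi+b\eta\|_1\geq c\big(\|\xi\|_1+\|\eta\|_1\big)
\qquad\text{for all }\xi,\eta\in\ell^1(G)^d.\]
\end{defintro}

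This condition yields functions whose translates do more than separate points.

\begin{thmintro}\label{thm:introMain}
Let $G$ be a $d$-doubling group, and let $G\acton X$ be an amenable action on a
compact metrizable space. Then there are $d$ functions in $C(X,\R)$ whose
translates span a dense linear subspace. In particular, $X$ embeds
equivariantly into $([0,1]^d)^G$, and the embedding extends to an affine
equivariant embedding of $\Prob(X)$.
\end{thmintro}

The class of groups to which this applies is as large as it could be; see
Section~\ref{sec:examples}.

\begin{thmintro}\label{thm:introExamples}
Let $G$ be a countable group.
\begin{enumerate}
\item If $G$ contains a nonabelian free group, then $G$ is $1$-doubling.
\item If $G$ is nonamenable, then $G$ is $d$-doubling for some $d\in\N$.
\end{enumerate}
\end{thmintro}

Part~(1) covers all nonelementary hyperbolic groups, all acylindrically
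hyperbolic groups and, by the Tits alternative, all nonamenable linear groups.
Putting the two theorems together, we arrive at a characterization of
amenability.

\begin{corintro}\label{cor:intro}
A countable group $G$ is nonamenable if and only if there is $d\in\N$ such that
every amenable action of $G$ on a compact metrizable space embeds into
$([0,1]^d)^G$. If $G$ contains $\F_2$, then this holds with $d=1$.
\end{corintro}

The usual route to an embedding theorem is to show that $I_f$ is injective for
a generic $f$. That statement is false in our setting, for every $d$; see
Proposition~\ref{prop:nongeneric}. We construct $f$ by solving an infinite
system of convolution equations instead.

Several ingredients have a history. Ornstein and Weiss \cite{OW} discovered that
a linear equivariant map over $\F_2$ can send one copy of a shift onto two, and
iterating such a map is the standard way of passing from two copies to
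infinitely many. Bartholdi and Kielak \cite{BK} constructed, over every
nonamenable group, injective maps between free modules that lower the rank.
Theorem~\ref{thm:introExamples}(2) is a version of their result with an
$\ell^1$-estimate. Our proof of it combines Kashin's almost Euclidean subspaces
\cite{Kas} with the design of Tanner codes \cite{Tan}; for finite graphs, these
two were combined in \cite{GLR}. Gardella, Geffen, Kranz and Naryshkin
\cite{GGKN} used approximately equivariant maps $X\to\Prob(G)$ to move
paradoxical configurations from the group to the space, and
Lemma~\ref{lma:transfer} is a linear variant of this technique.

For nonamenable groups without free subgroups, we do not determine the best
value of $d$. We expect the answer to be the same as for $\F_2$.

\begin{cnjintro}
Every amenable action of a countable nonamenable group $G$ on a compact
metrizable space embeds into $[0,1]^G$.
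\end{cnjintro}

\section{Amenable actions and convolution of measures}

This section fixes notation and shows that lower bounds for convolution
operators pass from a group to its amenable actions. Groups are countable and
discrete, and all functions and measures are real-valued. We regard $\Prob(G)$
as a subset of $\ell^1(G)$, on which $G$ acts by $(g\cdot\xi)(h)=\xi(g^{-1}h)$.

\begin{df}[\cite{ADR}]\label{df:amenable}
An action of $G$ on a compact metrizable space $X$ is \emph{amenable} if for
every finite set $F\subseteq G$ and every $\varepsilon>0$ there is a continuous
map $m\colon X\to\Prob(G)$ with
\[\|m(g\cdot x)-g\cdot m(x)\|_1\leq\varepsilon
\qquad\text{for all }g\in F\text{ and }x\in X.\]
\end{df}

Let $G\acton X$ be any action on a compact metrizable space. We write $M(X)$
for the space of finite signed Borel measures with the total variation norm,
and $g\cdot\nu$ for the pushforward of $\nu$ under $g$. We give $C(X)^d$ the
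maximum of the norms of the coordinates, and we give $M(X)^d$ and $\ell^1(G)^d$
their sum. Thus $M(X)^d$ is the dual of $C(X)^d$.

An element of $M_d(\R[G])$ is a finite sum $a=\sum_g a_g g$ with
$a_g\in M_d(\R)$. It acts on $M(X)^d$ by $a\nu=\sum_g a_g(g\cdot\nu)$, and by
the same formula on $E^d$ for any other space $E$ with a linear $G$-action. The
operator $a$ on $M(X)^d$ is the adjoint of the operator $a^\dagger$ on $C(X)^d$
defined by
\begin{equation}\label{eq:dagger}
(a^\dagger f)(x)=\sum_{g}a_g^{T}f(g\cdot x).
\end{equation}
Observe that every coordinate of $a^\dagger f$ is a finite linear combination
of translates of coordinates of $f$.

\begin{df}\label{df:doublingAction}
An action $G\acton X$ is \emph{$d$-doubling} if there are $a,b\in M_d(\R[G])$
and $c>0$ such that
\[\|a\mu+b\nu\|\geq c\big(\|\mu\|+\|\nu\|\big)
\qquad\text{for all }\mu,\nu\in M(X)^d.\]
\end{df}

The next lemma is the only point in the proof of Theorem~\ref{thm:introMain}
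where amenability of the action is used.

\begin{lma}\label{lma:transfer}
Every amenable action of a $d$-doubling group on a compact metrizable space is
$d$-doubling.
\end{lma}
\begin{proof}
Let $G\acton X$ be such an action, and take $a$, $b$ and $c$ as in
Definition~\ref{df:doubling}. Consider $E=\ell^1(G,M(X))$ with the action
$(g\cdot\theta)(t)=\theta(g^{-1}t)$, which does not involve the action on $X$.
We give $E^d$ the sum of the norms of the coordinates.
\smallskip

\textbf{Claim:} \emph{we have
$\|a\theta+b\theta'\|\geq c(\|\theta\|+\|\theta'\|)$ for all
$\theta,\theta'\in E^d$.}

Only countably many measures occur among the values of $\theta$ and $\theta'$,
so they are all absolutely continuous with respect to a single
$\kappa\in\Prob(X)$. Taking densities and using Tonelli's theorem, we may view
$\theta$ and $\theta'$ as integrable functions $x\mapsto\theta_x$ and
$x\mapsto\theta'_x$ with values in $\ell^1(G)^d$. Then
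\begin{align*}
\|a\theta+b\theta'\|&=\int_X\|a\theta_x+b\theta'_x\|_1\,d\kappa(x)\\
&\geq c\int_X\big(\|\theta_x\|_1+\|\theta'_x\|_1\big)\,d\kappa(x)
=c\big(\|\theta\|+\|\theta'\|\big),
\end{align*}
which proves the claim.
\smallskip

Let $F\subseteq G$ be a finite set supporting $a$ and $b$, let $\varepsilon>0$,
and choose $m$ as in Definition~\ref{df:amenable}. For $t\in G$, define
$m_t\in C(X)$ by $m_t(x)=m(x)(t)$, and define $J\colon M(X)\to E$ by
\[(J\nu)(t)=t^{-1}\cdot(m_t\nu).\]
The functions $m_t$ are nonnegative and sum to $1$, so $J$ is a linear
isometry. For $g,t\in G$ we have
\[J(g\cdot\nu)(t)=t^{-1}g\cdot\big((m_t\circ g)\nu\big)
\quad\text{and}\quad
(g\cdot J\nu)(t)=t^{-1}g\cdot\big(m_{g^{-1}t}\nu\big).\]
Summing the norms of the differences over $t$, we find for $g\in F$ that
\[\|J(g\cdot\nu)-g\cdot J\nu\|
=\int_X\|m(g\cdot x)-g\cdot m(x)\|_1\,d|\nu|(x)\leq\varepsilon\|\nu\|.\]
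Apply $J$ to tuples coordinatewise, and let $K$ be the sum of the absolute
values of all entries of the matrices $a_g$ and $b_g$, for $g\in F$. For
$\mu,\nu\in M(X)^d$, the last estimate and the claim give
\begin{align*}
\|a\mu+b\nu\|=\|J(a\mu+b\nu)\|
&\geq\|aJ\mu+bJ\nu\|-K\varepsilon\big(\|\mu\|+\|\nu\|\big)\\
&\geq(c-K\varepsilon)\big(\|\mu\|+\|\nu\|\big).
\end{align*}
Since $K$ does not depend on $\varepsilon$, the lemma follows.
\end{proof}

\section{Doubling gives embeddings}

We now show that a doubling action allows countably many functions to be stored
in $d$ of them. We use the following form of the open mapping theorem
\cite[Theorem~4.13]{Rud}: if $T\colon Y\to Z$ is a bounded operator between
Banach spaces and $\|T^*z^*\|\geq c\|z^*\|$ for all $z^*\in Z^*$, then the image
under $T$ of the open unit ball contains the open ball of radius $c$.

\begin{lma}\label{lma:store}
Let $G\acton X$ be a $d$-doubling action on a compact metrizable space. Then
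there are $a,b\in M_d(\R[G])$ such that the operators $A=a^\dagger$ and
$B=b^\dagger$ have the following property. For every sequence
$(\varphi_k)_{k\geq0}$ in the closed unit ball of $C(X)^d$, there is
$f\in C(X)^d$ with $\|f\|\leq1$ and
\[AB^kf=\varphi_k\qquad\text{for all }k\geq0.\]
\end{lma}
\begin{proof}
Take $a$ and $b$ as in Definition~\ref{df:doublingAction}, rescaled so that
$c=4$. The adjoint of the operator $(A,B)\colon C(X)^d\to C(X)^{2d}$ is
$(\mu,\nu)\mapsto a\mu+b\nu$. Hence for all $\varphi,\psi\in C(X)^d$ there is
$h\in C(X)^d$ with
\begin{equation}\label{eq:solve}
Ah=\varphi,\qquad Bh=\psi,\qquad
\|h\|\leq\tfrac12\max\{\|\varphi\|,\|\psi\|\}.
\end{equation}

Fix $k\geq0$. Use \eqref{eq:solve} to choose $h_k$ with $Ah_k=\varphi_k$ and
$Bh_k=0$. Then use it successively for $j=k-1,\ldots,0$ to choose $h_j$ with
$Ah_j=0$ and $Bh_j=h_{j+1}$. Put $f_k=h_0$, so that $\|f_k\|\leq2^{-k-1}$. We
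have $B^jf_k=h_j$ for $j\leq k$, and $B^jf_k=0$ for $j>k$. Consequently,
\[AB^jf_k=\begin{cases}\varphi_k,&\text{if }j=k,\\0,&\text{if }j\neq k.\end{cases}\]
The series $f=\sum_{k\geq0}f_k$ converges uniformly, and $\|f\|\leq1$. As each
$AB^j$ is bounded, we obtain $AB^jf=\varphi_j$ for all $j$.
\end{proof}

Together with Lemma~\ref{lma:transfer}, the next result proves
Theorem~\ref{thm:introMain}.

\begin{thm}\label{thm:embedding}
Let $G\acton X$ be a $d$-doubling action on a compact metrizable space. Then
there is $f\in C(X)^d$ such that the translates of the coordinates of $f$ span
a dense subspace of $C(X)$. Moreover, there is an affine equivariant embedding
of $\Prob(X)$, with the weak$^*$ topology, into $([0,1]^d)^G$. Its restriction
to the point masses is an equivariant embedding of $X$.
\end{thm}
\begin{proof}
Since $X$ is metrizable, the closed unit ball of $C(X)^d$ has a dense sequence
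$(\varphi_k)_{k\geq0}$. Let $f$ be the function that Lemma~\ref{lma:store}
provides for this sequence, and let $W\subseteq C(X)$ be the linear span of the
translates of its coordinates. By \eqref{eq:dagger}, all coordinates of
$\varphi_k=AB^kf$ lie in $W$. Thus $W$ is dense.

Write $\mathbf{1}=(1,\ldots,1)\in\R^d$, and define
$\Phi\colon\Prob(X)\to([0,1]^d)^G$ by
\[\Phi(\nu)_h=\frac12\Big(\mathbf{1}+\int_Xf(h\cdot x)\,d\nu(x)\Big).\]
This map is affine and continuous, and $\Phi(g\cdot\nu)_h=\Phi(\nu)_{hg}$ for
all $g,h\in G$. If $\Phi(\mu)=\Phi(\nu)$, then $\mu-\nu$ annihilates $W$, and so
$\mu=\nu$. Since $\Prob(X)$ is compact, $\Phi$ is an embedding.
\end{proof}

The function $f$ was chosen with care, and this cannot be avoided. The
following proposition applies in particular when $G\acton Y$ is amenable. In
that case $G\acton X$ is amenable too, as one sees by composing the maps in
Definition~\ref{df:amenable} with the projection $X\to Y$.

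\begin{prop}\label{prop:nongeneric}
Let $G\acton Y$ be an action on a nonempty compact metrizable space, let
$d\in\N$, and let $G$ act diagonally on
\[X=Y\times([0,1]^d)^G\times[0,1]^G.\]
Then the set of $f\in C(X,[0,1]^d)$ for which $I_f$ is injective is not dense.
\end{prop}
\begin{proof}
Define $f_0(y,u,v)=u_{1_G}$, so that $f_0(h\cdot(y,u,v))=u_h$. Let
$f\in C(X,[0,1]^d)$ satisfy $\|f-f_0\|\leq\frac12$. For fixed $y\in Y$ and
$v\in[0,1]^G$, the formula
\[\Psi(u)_h=\tfrac12\mathbf{1}+u_h-f\big(h\cdot(y,u,v)\big)\]
defines a continuous self-map of the compact convex set $([0,1]^d)^G$. By the
Schauder--Tychonoff theorem, it has a fixed point $u$. For this $u$, the
configuration $I_f(y,u,v)$ is constant with value $\frac12\mathbf{1}$. Two
different choices of $v$ therefore give two points of $X$ with the same image
under $I_f$.
\end{proof}

\section{Examples of doubling groups}\label{sec:examples}

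In this section we prove Theorem~\ref{thm:introExamples} and
Corollary~\ref{cor:intro}. We start with the case $d=1$, where a ping-pong
configuration of six sets is enough.

\begin{lma}\label{lma:pingpong}
Let $G$ act measurably on a measurable space $Z$. Suppose that there are
$g_1,\ldots,g_6\in G$ and pairwise disjoint measurable sets
$A_1,\ldots,A_6\subseteq Z$ such that, for each $z\in Z$, we have
$g_i\cdot z\notin A_i$ for at most one index $i$. Set $a=g_1+g_2+g_3$ and
$b=g_4+g_5+g_6$. Then
\[\|a\mu+b\nu\|\geq\|\mu\|+\|\nu\|\]
for all finite signed measures $\mu$ and $\nu$ on $Z$.
\end{lma}
\begin{proof}
Put $\nu_i=\mu$ for $i\leq3$ and $\nu_i=\nu$ for $i\geq4$. Write
$g_i\cdot\nu_i=\alpha_i+\beta_i$, where $\alpha_i$ is the restriction to $A_i$
and $\beta_i$ is the restriction to its complement. The sets
$g_i^{-1}(Z\setminus A_i)$ are pairwise disjoint by assumption, and hence
\[\sum_{i=1}^6\|\beta_i\|=\sum_{i=1}^6|\nu_i|\big(g_i^{-1}(Z\setminus A_i)\big)
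\leq\|\mu\|+\|\nu\|.\]
The measures $\alpha_i$ are mutually singular, and
$\|\alpha_i\|=\|\nu_i\|-\|\beta_i\|$. It follows that
\[\|a\mu+b\nu\|\geq\sum_{i=1}^6\big(\|\alpha_i\|-\|\beta_i\|\big)
=3\big(\|\mu\|+\|\nu\|\big)-2\sum_{i=1}^6\|\beta_i\|\geq\|\mu\|+\|\nu\|.\qedhere\]
\end{proof}

\begin{prop}\label{prop:free}
A countable group that contains a nonabelian free group is $1$-doubling.
\end{prop}
\begin{proof}
Such a group $G$ has a free subgroup $H$ of rank six. Let $g_1,\ldots,g_6$ be a
basis of $H$, and let $A_i\subseteq H$ consist of the reduced words whose first
letter is $g_i$. If $h\in H$ satisfies $g_ih\notin A_i$, then the first letter
of $h$ is $g_i^{-1}$, which determines $i$. Lemma~\ref{lma:pingpong}, applied
with $Z=H$, gives $a,b\in\R[H]$ with
\[\|a\xi+b\eta\|_1\geq\|\xi\|_1+\|\eta\|_1\]
for all $\xi,\eta\in\ell^1(H)$. As a module over $H$, the space $\ell^1(G)$ is
the $\ell^1$-sum of copies of $\ell^1(H)$ indexed by the right cosets of $H$.
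The same inequality therefore holds on $\ell^1(G)$.
\end{proof}

Lemma~\ref{lma:pingpong} also applies to some actions that are not amenable.
Following \cite{LS}, we call $G\acton Z$ a \emph{strong boundary action} if for
all nonempty open sets $U,V\subseteq Z$ there is $g\in G$ with
$g(Z\setminus V)\subseteq U$. The action of Thompson's group $T$ on the circle
is an example.

\begin{eg}\label{eg:boundary}
Let $G\acton X$ be an action on a compact metrizable space that factors onto a
strong boundary action on an infinite compact Hausdorff space. Then $X$ embeds
equivariantly into $[0,1]^G$.
\end{eg}
\begin{proof}
Let $\pi\colon X\to Z$ be the factor map. Choose pairwise disjoint nonempty open
sets $U_1,\ldots,U_6\subseteq Z$, and elements $g_i\in G$ with
$g_i(Z\setminus U_i)\subseteq U_i$. Put $A_i=\pi^{-1}(U_i)$. If
$g_i\cdot x\notin A_i$, then $x\in A_i$, and this happens for at most one $i$.
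Thus $G\acton X$ is $1$-doubling by Lemma~\ref{lma:pingpong}, and
Theorem~\ref{thm:embedding} applies.
\end{proof}

For a general nonamenable group, we replace ping-pong by a spectral gap. The
translates that we add up may then overlap, and matrix coefficients are used to
keep them from cancelling. They come from the following theorem.

\begin{thm}[Kashin \cite{Kas}]\label{thm:Kashin}
There is a constant $C\geq1$ such that, for every $d\in\N$, the space $\R^{3d}$
has a subspace $V$ of dimension $2d$ satisfying
\[\sqrt{3d}\,\|v\|_2\leq C\|v\|_1\qquad\text{for all }v\in V.\]
\end{thm}

We keep this meaning of $C$, and we write $\lambda$ for the left regular
representation of $G$ on $\ell^2(G)$.

\begin{prop}\label{prop:gap}
Let $G$ be a countable group, and let $s_1,\ldots,s_d\in G$ be elements, not
necessarily distinct, such that
\[\Big\|\frac1d\sum_{i=1}^d\lambda(s_i)\Big\|\leq\frac1{32C^2}.\]
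Then $G$ is $d$-doubling.
\end{prop}
\begin{proof}
Set $N=3d$ and $L=8C^2$. Repeating the given list three times, we obtain
$s_1,\ldots,s_N\in G$ with
\begin{equation}\label{eq:gap}
\Big\|\frac LN\sum_{i=1}^N\lambda(s_i)\Big\|\leq\frac14.
\end{equation}
Let $V\subseteq\R^N$ be as in Theorem~\ref{thm:Kashin}. Since
$(t-\tau)_+\leq t^2/\tau$ for $t\geq0$ and $\tau>0$, every nonzero $v\in V$
satisfies
\begin{equation}\label{eq:flat}
\sum_{i=1}^N\Big(|v_i|-\frac LN\|v\|_1\Big)_+
\leq\frac{N\|v\|_2^2}{L\|v\|_1}\leq\frac18\|v\|_1.
\end{equation}
The inequality between the outer terms also holds for $v=0$.

We identify $\ell^1(G)^N$ with $\ell^1(G,\R^N)$. Let $D\in M_N(\R[G])$ be the
diagonal matrix with entries $s_1,\ldots,s_N$, so that
$(D\xi)_i(h)=\xi_i(s_i^{-1}h)$. Note that $D$ is an isometry.
\smallskip

\textbf{Claim:} \emph{we have $\|D\xi-\zeta\|_1\geq\frac12\|\xi\|_1$ for all
$\xi,\zeta\in\ell^1(G,V)$.}

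Put $p(h)=\|\xi(h)\|_1$ and $q(h)=\|\zeta(h)\|_1$ for $h\in G$, and consider the
overlap
\[\Omega=\sum_{h\in G}\sum_{i=1}^N\min\big\{|\xi_i(s_i^{-1}h)|,|\zeta_i(h)|\big\}.\]
Any nonnegative numbers $\alpha,\beta,\alpha',\beta'$ satisfy
\[\min\{\alpha,\beta\}\leq(\alpha-\alpha')_++(\beta-\beta')_++\sqrt{\alpha'\beta'}.\]
We apply this to each term of $\Omega$, with $\alpha'=\frac LNp(s_i^{-1}h)$ and
$\beta'=\frac LNq(h)$. By \eqref{eq:flat} and then \eqref{eq:gap},
\begin{align*}
\Omega&\leq\frac18\|\xi\|_1+\frac18\|\zeta\|_1
+\frac LN\sum_{i=1}^N\big\langle\lambda(s_i)\sqrt p,\sqrt q\big\rangle\\
&\leq\frac18\|\xi\|_1+\frac18\|\zeta\|_1+\frac14\sqrt{\|\xi\|_1\|\zeta\|_1}\\
&\leq\frac14\big(\|\xi\|_1+\|\zeta\|_1\big).
\end{align*}
For real numbers $x$ and $y$ we have $|x-y|\geq|x|+|y|-2\min\{|x|,|y|\}$. Hence
\[\|D\xi-\zeta\|_1\geq\|\xi\|_1+\|\zeta\|_1-2\Omega\geq\tfrac12\|\xi\|_1,\]
and the claim is proved.
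\smallskip

Given $\xi\in\ell^1(G,V)$, let $\zeta(h)$ be a point of $V$ closest to
$(D\xi)(h)$ in the norm $\|\cdot\|_1$. Then
$\|\zeta(h)\|_1\leq2\|(D\xi)(h)\|_1$, so $\zeta$ belongs to $\ell^1(G,V)$. The
claim now reads
\begin{equation}\label{eq:dist}
\sum_{h\in G}\operatorname{dist}\big((D\xi)(h),V\big)\geq\tfrac12\|\xi\|_1.
\end{equation}
Choose an injective linear map $P\colon\R^{2d}\to\R^N$ with image $V$, and a
linear map $R\colon\R^N\to\R^d$ with kernel $V$. As these spaces are finite
dimensional, there is $\gamma>0$ such that
\[\|Pw\|_1\geq\gamma\|w\|_1\quad\text{and}\quad
\|Ry\|_1\geq\gamma\operatorname{dist}(y,V)\]
for all $w\in\R^{2d}$ and $y\in\R^N$. The product $RDP$ is a $d\times2d$ matrix
over $\R[G]$, and \eqref{eq:dist} shows that
\[\|RDP\omega\|_1\geq\tfrac12\gamma^2\|\omega\|_1
\qquad\text{for all }\omega\in\ell^1(G)^{2d}.\]
Its two $d\times d$ blocks are the required elements $a$ and $b$.
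\end{proof}

\begin{cor}\label{cor:nonamenable}
Every countable nonamenable group is $d$-doubling for some $d\in\N$.
\end{cor}
\begin{proof}
By Kesten's criterion \cite{Kes}, such a group has a finite symmetric subset $S$
for which $T=\frac1{|S|}\sum_{s\in S}\lambda(s)$ satisfies $\|T\|<1$. Choose
$k\in\N$ with $\|T\|^k\leq1/(32C^2)$. The operator $T^k$ is an average of
$d=|S|^k$ unitaries of the form $\lambda(s)$, so Proposition~\ref{prop:gap}
applies.
\end{proof}

Proposition~\ref{prop:free} and Corollary~\ref{cor:nonamenable} together give
Theorem~\ref{thm:introExamples}. It remains to deduce the characterization of
amenability.

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
If $G$ is nonamenable, or if it contains $\F_2$, the assertion follows from
Theorems~\ref{thm:introMain} and~\ref{thm:introExamples}. Now let $G$ be
amenable and let $d\in\N$. All actions of $G$ are amenable, and in particular so
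is the trivial action on $[0,1]^{d+1}$. An equivariant embedding of this action
into $([0,1]^d)^G$ would take values in the set of fixed points, which is
homeomorphic to $[0,1]^d$. No such embedding exists, by invariance of domain.
\end{proof}

\end{document}
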